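\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gh}{\widehat{\mathfrak{g}}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathrm{G}_2}
\newcommand{\FF}{\mathrm{F}_4}
\newcommand{\EE}{\mathrm{E}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\ot}{\otimes}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}

\begin{document}

\title[Theta functions and branched covers]{Rank-level duality and generalized theta functions for all simple groups via branched covers}
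\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every simple simply-connected group $G$, simply-laced or not, and every smooth curve $C$, we show that the generalized $G$-theta functions of level $k$ on $C$ are spanned by those of level one on the $k$-sheeted covers of $C$. For $\SL_r$ this implies strange duality. The proof rests on a rank-level duality valid for every simple Lie algebra, in which the dual affine algebra is replaced by an algebra of cut and join operators.
\end{abstract}

\maketitle

\section{Introduction}

Fix a simple simply-connected complex Lie group $G$ and a compact Riemann surface $C$ of genus at least $2$. Let $\cL$ be the positive generator of the Picard group of the stack $\cM_C(G)$ of $G$-bundles, and let $V_k(C)=H^0(\cM_C(G),\cL^{k})$ be the Verlinde space of level $k$. Its dimension is given by the Verlinde formula. A basic problem is to construct its elements geometrically.

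\bigskip

For $G=\GG$ and $k=1$, Gr\'egoire and Pauly \cite{GP} described this space by means of $\SL_2$-theta functions and found a spanning family of divisors on a general curve. We show that, for every group, level one accounts for all levels. A cover $\pi:C'\to C$ of degree $k$ gives a morphism $\cM_C(G)\to\cM_{C'}(G)$, $E\mapsto\pi^*E$, and hence a linear map
$$ r_\pi: V_1(C')\longrightarrow V_k(C). $$

\noindent{\bf Theorem I.} For every $G$, $C$ and $k\geq 1$, the images of the maps $r_\pi$ span $V_k(C)$. It suffices to use the covers which are totally ramified over a given point of $C$.

\bigskip

The same holds for conformal blocks with arbitrary weights (Proposition \ref{parabolic}). Behind Theorem I lies a local statement. Let $H$ be the direct sum of the irreducible integrable $\gh$-modules of level one. The substitution $t=w^a$ turns $H$ into a module $H[a]$ of level $a$. Decompose
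\begin{equation}\label{Fk}
\cF_k=\bigoplus_{a_1+\dots+a_r=k}H[a_1]\ot\cdots\ot H[a_r]=\bigoplus_{\lambda}\cH_\lambda\ot M_\lambda ,
\end{equation}
where the $\cH_\lambda$ are the irreducible modules of level $k$. The covers $t=z^a(z-1)^b$ of $\PP^1$ give operators which join two factors of \eqref{Fk} or cut one factor in two. Together with permutations and projections they generate a graded algebra $\cT_k$ commuting with $\gh$ (section \ref{joins}).

\bigskip

\noindent{\bf Theorem II.} For every simple Lie algebra and every $k$, the graded $\cT_k$-modules $M_\lambda$ are non-zero, irreducible and pairwise non-isomorphic, even up to a shift of the grading.

\bigskip

For $\SL_r$, the strange duality of Belkale \cite{Be1,Be2} and Marian--Oprea \cite{MO} says that $V_k(C)$ is spanned by the theta divisors of bundles of rank $k$. Combined with spectral covers \cite{BNR}, it gives the first assertion of Theorem I for this group. There is a symplectic analogue \cite{A,Be2}; for the orthogonal case see \cite{MW}. The local counterparts are the dualities of Frenkel \cite{F} and Hasegawa \cite{H}. All of these need a second classical group of rank about $k$. The strange dualities for exceptional groups in \cite{BP,M} concern level one. Here the part of the second group is played by the covers.

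\bigskip

The modules $H[a]$ were studied in \cite{KW2,Bo}, and their relation to covers is that of permutation orbifolds \cite{BDM,G2}. Our use of flatness and sewing follows \cite{Be2,P}. The main new ingredient is a descent on the energy, based on two degree estimates on one-dimensional spaces of covers.

\bigskip

Theorem I gives a criterion for semistability. Recall that $\cM_{C'}(\EE_8)$ carries a unique theta divisor $\Delta_{C'}$ of level one.

\bigskip

\noindent{\bf Corollary.} A $G$-bundle $E$ on $C$ is semistable if and only if, for some cover $\pi$, some theta function of level one does not vanish at $\pi^*E$. In particular an $\EE_8$-bundle is semistable if and only if $\pi^*E\notin\Delta_{C'}$ for some cover.

\bigskip

Section 2 recalls the facts we use, introduces $\cT_k$ and establishes the estimates. Section 3 contains the proofs of the main theorems.

\section{Conformal blocks and covers}

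\subsection{Conformal blocks}\label{facts}
We normalize the invariant form of $\g$ by $(\theta,\theta)=2$. We write $P$ for the weight lattice, $Q^\vee$ for the lattice spanned by the long roots, $W$ for the Weyl group, $h$ for the dual Coxeter number, and $c=\dim\g/(1+h)$. Let $P_k$ be the set of dominant weights with $(\lambda,\theta)\le k$. For a curve $\X$ with marked points $p_i$ and local coordinates $t_i$, the space of blocks $V_k(\X;\vec\lambda)$ consists of the linear forms on $\bigotimes\cH_{\lambda_i}$ invariant under the $\g$-valued functions regular outside the $p_i$. We use the following results.

\begin{enumerate}
\item[(a)] Uniformization at a point $p$ identifies $V_k(C)$ with $V_k(C,p;0)$ \cite{KNR,LS}.
\item[(b)] In families, blocks form a vector bundle with a projectively flat connection $\nabla=\partial+\sum T(\chi_i)$. Here the $\chi_i$ are the vertical parts at the $p_i$ of a lift of $\partial$ to the punctured family, and $T$ is the Sugawara action \cite{TUY}.
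\item[(c)] If $\X_q$ is obtained from $\widetilde\X$ by sewing two points with a small parameter $q$, then contraction with $q^{L_0}$ converges and is a projectively flat isomorphism \cite{TUY,G1}
$$ s_q:\bigoplus_{\mu\in P_k}V_k(\widetilde\X;\vec\lambda,\mu,\mu^*)\longrightarrow V_k(\X_q;\vec\lambda). $$
\item[(d)] The connection is unitary (\cite[Theorem D]{T} and \cite{BK}). We need this only for the exceptional groups at level one, where the fusion category is pointed or Fibonacci, and only in genus $0$ and $1$. There the connection is made flat by the M\"obius structure and the translation structure respectively. In genus $1$ this multiplies $s_q$ by $q^{-c/24}$.
\end{enumerate}

\subsection{Tensor products and extremal vectors}
Consider the tensor product of two integrable modules with affine highest weights $\Lambda,\Lambda'$. Let
$$\Omega=\sum_{n,j}X_j(n)\ot X^j(-n)+K\ot D+D\ot K$$
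be the mixed term of the Casimir operator \cite{K}. We call $\Gamma=(\Lambda,\Lambda')-\Omega$ the \emph{gap}. On a component of highest weight $\nu=\Lambda+\Lambda'-\eta$ it equals
\begin{equation}\label{gap}
\Gamma=(\rho+\nu,\eta)+\tfrac12|\eta|^2\ \geq 0 .
\end{equation}
It vanishes only on the Cartan component $\eta=0$.

A highest weight vector is determined by its leading term $v_\Lambda\ot v'$. We say that it is of \emph{extremal type} if $v'$ is an extremal weight vector. Let $\Gamma_0$ be the squared length of a short root. If $\Gamma\le\Gamma_0$, then by \eqref{gap} either $\eta=0$, or $\eta$ is a simple root at which both $\Lambda$ and $\Lambda'$ have Dynkin label $1$. So \emph{a highest weight vector with $\Gamma\le\Gamma_0$ is of extremal type.}

Suppose that $\Lambda'$ has level one and that the vector is not of extremal type. Let $\mu'$ be the weight of $v'$ and $\mu<\Lambda'$ its dominant conjugate. Then
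\begin{equation}\label{nonext}
\Omega=(\Lambda,\mu')+\tfrac12\left(|\mu'+\rho|^2-|\Lambda'+\rho|^2\right)\le(\Lambda,\mu)-N,
\end{equation}
where $N=\frac12(|\Lambda'+\rho|^2-|\mu+\rho|^2)$. Explicitly $N=(1+h)(L-h_y)$, where $\mu$ has finite part $y\in P_1$ and $L_0$-eigenvalue $L$, and $h_y$ is the conformal weight of $y$.

\bigskip

Write $H=\bigoplus_{x\in P_1}H_x$; we call $x$ a \emph{label}. Each $\beta\in P$ lies in $Wx+Q^\vee$ for a unique label $x$. Let $e^\beta\in H_x$ be an extremal unit vector of finite weight $\beta$. Its $L_0$-eigenvalue is
$$ \ell(\beta)=\tfrac12|\beta|^2+\epsilon(\beta),\qquad \epsilon(\beta)=h_x-\tfrac12|x|^2 . $$
In the simply-laced case $\epsilon=0$.

\begin{lem}\label{extremal}
\begin{enumerate}
\item[(i)] Up to a scalar, $e^\beta$ is the only vector of finite weight $\beta$ in $H$ with $L_0\le\ell(\beta)$.
\item[(ii)] For $\beta\in P_a$, the vector $e^\beta\in H[a]$ is a highest weight vector. We denote by $\cV_\beta\cong\cH_\beta$ the submodule it generates.
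\item[(iii)] If $\beta_1+\beta_2+\beta_3=0$, some level one block on the three-pointed sphere does not vanish on $e^{\beta_1}\ot e^{\beta_2}\ot e^{\beta_3}$.
\end{enumerate}
\end{lem}

\begin{proof}
The affine Weyl group reduces (i) to $\beta\in P_1$, where it is the inequality $N>0$ above. For (ii), note that an extremal vector is killed by the real root vectors whose root pairs non-negatively with its weight.

In the simply-laced case (iii) is clear from the lattice vertex operators. In the other cases we use the invariance of blocks under the torus-valued functions $z^{\mu}(z-1)^{\mu'}$, with $\mu,\mu'\in Q^\vee$. This reduces us to $\beta_i\in WP_1$, so that the three vectors have lowest degree in their modules. The level one block is then a duality pairing, Clifford multiplication (type B), the pairwise contraction of three exterior forms (type C), or the invariant trilinear form on the module of dimension $7$ or $26$. Each of these is non-zero on extremal vectors whose weights sum to zero.
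\end{proof}

\subsection{Joins and cuts}\label{joins}
The summands in the first decomposition \eqref{Fk} are the \emph{sectors}. We grade them by the \emph{energy} $E=\sum_jL_0^{(j)}/a_j$ and let $D$ act as $-E$. We view $M_\lambda$ as the space of highest weight vectors of finite weight $\lambda$. It contains $e^\lambda\in H[k]$.

Let $t=z^a(z-1)^b$. Give the points $0,1,\infty$ the coordinates $t^{1/a}$, $t^{1/b}$, $t^{-1/(a+b)}$, with any choice of roots. A level one block is then a map $\sigma$ from $H[a]\ot H[b]$ to the completion of $H[a+b]$, and it commutes with $\g[t,t^{-1}]$. Its components $\sigma_\delta$, which raise $E$ by $\delta$, are the \emph{joins}. Their adjoints are the \emph{cuts}; they come in the same way from the mirror image of the cover.

We let $\cT_k$ be generated by the joins and cuts applied to factors of a sector, the permutations of factors, and the projections on sectors and labels. It is graded and stable under adjoints.

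\begin{lem}\label{prv}
\begin{enumerate}
\item[(i)] No non-zero vector of $H[a+b]$ is killed by all the cuts to $H[a]\ot H[b]$.
\item[(ii)] If $v\in\cV_\beta\ot\cV_\gamma$ is a highest weight vector of extremal type and finite weight $\nu$, then $\langle e^\nu,\sigma v\rangle\neq0$ for some $\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
The map $v\mapsto\sigma(v\ot e^0)$ is the identity up to changes of coordinates. So the images of the joins span $H[a+b]$, which gives (i). For (ii), the form $\langle e^\nu,\sigma(\cdot)\rangle$ vanishes on $\widehat{\mathfrak n}_-(\cV_\beta\ot\cV_\gamma)$. For a suitable $\sigma$ it does not vanish on the leading term of $v$, by Lemma \ref{extremal}(iii). The highest weight vectors with the affine weight of $v$ form a line, so the form does not vanish on $v$.
\end{proof}

\emph{In the rest of section 2 the group $G$ is exceptional.} Thus $c=\frac{14}5,\frac{26}5,6,7,8$ for $\GG,\FF,\EE_6,\EE_7,\EE_8$.

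\subsection{An estimate in genus one}

\begin{prop}\label{torus}
Let $k\ge2$ and let $v\in H_x[k]$ be a homogeneous unit vector. Let $\delta_a$ be the least degree of a cut to $H[a]\ot H[k-a]$ which does not kill $v$. Then
$$ \sum_{a=1}^{k-1}a(k-a)\,\delta_a\le\frac c{24}(k^2-1). $$
\end{prop}

\begin{proof}
Let $p\ne o$ be a $k$-torsion point of an elliptic curve with origin $o$, and let $t$ be a function with divisor $k\,o-k\,p$. With the coordinates $t^{1/k}$ and $t^{-1/k}$, evaluation on $v\ot\bar v$ is a linear form on the level one blocks. Its norm $\psi(p)$ does not depend on the choice of $t$ or of the roots, since $v$ is homogeneous. By (d), $\sum_p\log\psi(p)$ is a subharmonic function on the $j$-line $\CC$.

We estimate it on $\CC^*/q^\ZZ$ as $q\to0$. Write $p=\zeta q^{a/k}$ with $\zeta^k=1$ and $0\le a<k$.

If $a=0$, then $t$ tends to $((z-1)/(z-\zeta))^k$, and the leading term of the sewing series is $q^{-c/24}\|v\|^2$. So $\psi(p)\asymp|q|^{-c/24}$. Every torsion point is of this form at some cusp, so our function is not identically $-\infty$.

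If $a>0$, put $b=k-a$. The curve is sewn from a cut cover and a join cover along two necks. Their parameters satisfy $|q_1|^a\asymp|q_2|^b$ and $|q_1q_2|\asymp|q|$, so $|q_1|^a\asymp|q|^{ab/k}$. By (c), $\psi(p)=O(|q|^{-c/24+ab\delta_a/k})$.

There are $k$ points for each $a>0$. If the inequality failed, the subharmonic function would tend to $-\infty$ at infinity, which is impossible.
\end{proof}

\subsection{Estimates in genus zero}
For $\GG$ and $\FF$ there are two labels $0$ and $\tau$. Let $\frac12|\beta|^2+\epsilon'(\beta)$ be the least $L_0$-eigenvalue in weight $\beta$ of the level one module \emph{not} containing $e^\beta$. We record these numbers and define a constant $d$:
$$
\begin{array}{c|ccccc}
 & h_\tau & (\epsilon,\epsilon')\text{ on }Q^\vee & (\epsilon,\epsilon')\text{ off }Q^\vee & \Gamma_0 & d\\ \hline
\GG & 2/5 & (0,\,2/5) & (1/15,\,2/3) & 2/3 & 3/5\\
\FF & 3/5 & (0,\,3/5) & (1/10,\,1/2) & 1 & 4/5
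\end{array}
$$
In type $\EE$ we have $\Gamma_0=2$ and we put $d=1$.

Let $a\ge b$ and $k=a+b$. Let $v\in\cV_\beta\ot\cV_\gamma\subset H_x[a]\ot H_y[b]$ be a homogeneous highest weight vector of norm $1$ and gap $\Gamma$. Then $-\Omega$ acts on $v$ by $X=X_0+\Gamma$, where
$$ X_0=\tfrac ba\ell(\beta)+\tfrac ab\ell(\gamma)-(\beta,\gamma)=\tfrac{|b\beta-a\gamma|^2}{2ab}+\tfrac ba\epsilon(\beta)+\tfrac ab\epsilon(\gamma). $$
Put $m=m(v)=\max\{-k\delta:\sigma_\delta v\ne0\}$. Put $m'=0$ if $a=b$, and otherwise
$$ m'=\ell(\beta-\gamma)+(a-b)\Big(\frac{\ell(\gamma)}b-\frac{\ell(\beta)}a\Big)=X_0+\epsilon(\beta-\gamma)-\epsilon(\beta)-\epsilon(\gamma). $$
In both cases $m'\le X_0$. For $a>b$, the least degree of a cut with a non-zero component $\cV_\beta\to\cV_\gamma\ot H[a-b]$ is $m'/(a-b)$. This follows from Lemma \ref{extremal}, applied to the leading term of the image of $e^\beta$.

\bigskip

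Consider the covers $t=z^a\left(\frac{z-u}{z-1}\right)^b$, with the points $0,u,\infty,1$ marked and the corresponding roots of $t^{\pm1}$ as coordinates. Evaluation on $v\ot\bar v$ is a holomorphic section $\xi_v(u)$ of the dual of the bundle of level one blocks. Changing the roots multiplies it by a phase which depends only on $\beta$ and $\gamma$. The bundle is unitary. It has rank two if $x=y=\tau$ and rank one otherwise. By (c), the section behaves as follows at the three boundary points.

\begin{itemize}
\item Near $u=0$ the cover is sewn from a join cover and its mirror image, with a parameter $q\sim u$. Up to units, the components of $\xi_v$ are the series $\sum_\delta q^{k\delta}\|\sigma_\delta v\|^2$. So $\|\xi_v\|\asymp|u|^{-m}$.

\item Near $u=1$, put $z'=(z-u)/(z-1)$. Then $(z-1)(z'-1)=1-u$ and $t=z^az'^b$, so that
$$t^{1/a}=z\Big(1+\frac ba\,\frac{1-u}{z-1}+\cdots\Big),\qquad t^{1/b}=z'\Big(1+\frac ab\,\frac{1-u}{z'-1}+\cdots\Big).$$
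At first order these changes of coordinates contribute $\frac baL_0\ot1+\frac ab1\ot L_0$. The currents passing through the neck contribute $-\sum X_j(an)\ot X^j(-bn)$; the other modes have zero expectation in $v$. The sum is $-\Omega$. Hence the component of $\xi_v$ with label $0$ in the neck is
$$ 1+X(1-u)+O((1-u)^2). $$
The other component, if there is one, is $O(|1-u|^{h_\tau})$.

\item Near $u=\infty$, if $a>b$, the cover is sewn from a cut of $a$ into $(b,a-b)$ and a join, with a parameter of size $1/u$. So $\xi_v=O(|u|^{-m'})$. If $a=b$, exchanging the points $\infty$ and $1$ replaces $1/u$ by $1-1/u$ and transposes the factors of $\bar v$. So $\xi_v$ is again $O(|u|^{-m'})$, and it is $O(|u|^{-h_\tau})$ if $\{x,y\}=\{0,\tau\}$.
\end{itemize}

By subharmonicity, a section whose three orders of vanishing have positive sum is zero. In rank one we obtain a polynomial $R$ with
\begin{equation}\label{poly}
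\xi_v=u^{-m}R(u),\qquad R(1)=1,\qquad \deg R\le m-m',\qquad X=m-R'(1).
\end{equation}

\begin{lem}\label{equal}
Let $G=\GG$ or $\FF$, $a=b$ and $m\le c/4$. If $x\neq y$, then $\Gamma=0$. If $x=y$, then $\Gamma\le|\alpha_x|^2$, where $\alpha_x$ is the affine simple root belonging to $x$. Moreover $\Gamma=0$ if $x=y=0$ and $m<1$, or if $x=y=\tau$ and $m<d$.
\end{lem}

\begin{proof}
If $x\ne y$, then $\deg R\le m-h_\tau<1$ and $X_0\ge h_\tau$. So $\Gamma=m-X_0\le c/4-h_\tau<\Gamma_0$, and $\Gamma=0$.

Let $x=y$. Regard $v$ as a vector of $H[1]\ot H[1]$, which changes neither $\xi_v$ nor $m$. Let $v_\pm$ be its symmetric and skew parts, normalized when non-zero. Then $m(v_\pm)\le m$, and $X$ is a convex combination of the corresponding coefficients $X(v_\pm)$.

We compare $v_\pm$ with the unit vectors $v^0_\pm$ proportional to $e^x\ot e^x$ and $e^x\wedge f_{\alpha_x}e^x$. These have $X=2\epsilon(x)$ and $X=2\epsilon(x)+|\alpha_x|^2$. Their values of $m$ are $0$ and $1$ if $x=0$, and $d-\frac25$ and $d$ if $x=\tau$.

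Put $n=1$ if $x=0$ and $n=h_\tau$ if $x=\tau$. The section $\xi_{v_\pm}-\xi_{v^0_\pm}$ vanishes to order at least $n$ at $u=1$, and by symmetry also at $u=\infty$. Its pole at $0$ has order less than $2n$. For $\FF$ and $x=\tau$ this uses $m\in\{\frac25,\frac45\}+\ZZ$. So the section is zero, and $v_\pm$ has the same $X$ and $m$ as $v^0_\pm$. Since $X_0\ge2\epsilon(x)$, the lemma follows.
\end{proof}

\begin{lem}\label{pair}
If $m<m'+d$, then $\Gamma=0$.
\end{lem}

\begin{proof}
In rank one, $R=1$ and $\Gamma=m-X_0<d<\Gamma_0$. Let $x=y=\tau$. By Lemma \ref{equal} we may assume $a>b$. Put $v^0=e^\beta\ot e^\gamma$. Then
$$m(v^0)=X_0+2\epsilon(\tau)-\epsilon(\beta+\gamma).$$
Modulo $\ZZ$, the number $m$ is congruent to $m(v^0)$ or to $X_0+2\epsilon(\tau)-\epsilon'(\beta+\gamma)$. If $m>m(v^0)$, it follows that
$$ m-m'\ge1+4\epsilon(\tau)-\epsilon'(\beta+\gamma)-\epsilon(\beta-\gamma). $$
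For $\FF$, both or neither of $\beta\pm\gamma$ lie in $Q^\vee$. For $\GG$, exactly one does. By the table the right side is at least $d$, contrary to the hypothesis.

So $m\le m(v^0)$. The orders of $\xi_v-\xi_{v^0}$ then have sum at least $-m(v^0)+m'+h_\tau\ge h_\tau-4\epsilon(\tau)>0$. Hence $\xi_v=\xi_{v^0}$ and $X=X_0$.
\end{proof}

\begin{lem}\label{positive}
Let $G$ be of type $\EE$.
\begin{enumerate}
\item[(i)] If $\deg R\le1$, then $R(0)\,(1-2abm/k^2)\le1$.
\item[(ii)] If $G=\EE_8$, $a=b=1$, $m=2$ and $v$ is symmetric or skew, then $\Gamma\le16$.
\end{enumerate}
\end{lem}

\begin{proof}
We use the fact that the sewing series at $u=0$ has non-negative coefficients.

(i) On the join cover, $t^{1/k}=z-b/k+O(1/z)$. So up to $O(q^2)$ the sewing is the M\"obius identification $(z-b/k)(z'-b/k)=1/q$. Taking the cross-ratio of the four marked points gives $u=q(1-2abq/k^2+O(q^2))$. The series is a constant multiple of
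$$ (1+O(q^2))\,\xi_v=q^{-m}\Big(R(0)+\big(1-R(0)+\tfrac{2abm}{k^2}R(0)\big)q+\cdots\Big). $$
Its first two coefficients have the same sign. As $\xi_v$ is a squared norm for $0<u<1$, that sign is positive.

(ii) Here $X_0=0$. The section $\xi_v$ is a polynomial of degree $2$ in $1/u$, preserved up to sign by $1/u\mapsto1-1/u$. Hence $\xi_v=1+\Gamma(1-u)/u^2$. Let $\varrho$ be the ratio of the two branch points, so that $u=4\sqrt\varrho/(1+\sqrt\varrho)^2$. The sewing series is $\xi_v$ times the series of $e^0\ot e^0$. The latter is the two-point function $(1-\varrho)^{-c/8}$ of the twist field, which has weight $c/16$. We obtain
$$ \frac1{1-\varrho}+\Gamma\,\frac{1-\varrho}{16\varrho}, $$
whose constant term is $1-\Gamma/16$.
\end{proof}

\begin{lem}\label{root}
Let $G$ be of type $\EE$ and $m\le X_0+1$. Suppose that some affine simple root does not occur in the element $\eta$ of \eqref{gap}. Then $\langle e^\nu,\sigma v\rangle\ne0$, where $\nu$ is the finite weight of $v$.
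\end{lem}

\begin{proof}
We may assume $\eta\neq0$. The simple roots occurring in $\eta$ define a finite-dimensional simply-laced semisimple subalgebra $\lf\subset\gh$. We have $v\in U_\beta\ot U_\gamma$, where $U_\beta=U(\lf)e^\beta$.

The elements of $\lf$ are loops in $t$, and they can be multiplied by functions $f$ on the cover, with $K\ot f$ acting by $\operatorname{Res}f\,dt/t$. In this way $\lf[w]$ acts on $H[a]$ as part of a level one action of $\widehat\lf$, and $D_\beta=U(\lf[w])e^\beta$ is a level one Demazure module. By \cite{FL} such a module is a local Weyl module. That is, it is universal among the finite-dimensional graded $\lf[w]$-modules generated by a highest weight vector of its weight.

The algebra $\lf[z]$ acts on $D_\beta\ot D_\gamma$ by expansion at $z=0$ and $z=1$, and $e^\beta\ot e^\gamma$ is a cyclic vector. Let $F_j$ be the resulting filtration by the degree in $z$. The map $\sigma$ commutes with $\lf[z]$, its lowest term on $e^\beta\ot e^\gamma$ is $e^{\beta+\gamma}$, and $z=w+O(1)$ at infinity. Taking lowest terms therefore gives a surjection
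$$\operatorname{gr}_F(D_\beta\ot D_\gamma)\longrightarrow D_{\beta+\gamma}.$$
By universality it is an isomorphism. So a vector of $F_j\setminus F_{j-1}$ lying in a weight space of $U_\beta\ot U_\gamma$ has $m=X_0+j$. Hence $v\in F_1$.

Now project $D_\beta\ot D_\gamma$ onto its quotient $U_\beta\ot U_\gamma$, where $Z\ot z$ acts as $1\ot Z$. It follows that $v$ lies in the $\lf$-module generated by $e^\beta\ot\lf\,e^\gamma$. Thus $\eta$ is a root $\alpha$ of $\lf$, and modulo $\mathfrak n_-(U_\beta\ot U_\gamma)$ the vector $v$ is a non-zero multiple of $e^\beta\ot f_\alpha e^\gamma$.

Let $l,l'$ be the pairings of $\alpha$ with the affine weights of $e^\beta,e^\gamma$. Both are positive, since otherwise $e^\beta\ot f_\alpha e^\gamma$ would be zero or equal to $f_\alpha(e^\beta\ot e^\gamma)$. By the lattice vertex operator formula, $\langle e^\nu,\sigma(e^\beta\ot f_\alpha e^\gamma)\rangle$ is a non-zero multiple of
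$$ \operatorname{Res}_{z=1}\,z^{-l}(z-1)^{-l'}dz=\pm\binom{l+l'-2}{l-1}\neq0. $$
\end{proof}

\section{Proof of the Main Theorems}

We first note a consequence of Theorem II at a given level $k$.

\medskip
\noindent(P) \emph{For every finite-dimensional $Z\subset\bigoplus_\mu M_\mu$ and every $\lambda$, some element of degree $0$ of $\cT_k$ acts on $Z$ as the orthogonal projection onto $\CC e^\lambda$.}
\medskip

Indeed, the elements of degree $0$ which map $H[k]$ to itself form a $*$-algebra. It acts on $\CC e^\lambda$ by a character, by Lemma \ref{extremal}(i). If this character also occurs on a homogeneous $v\in M_\mu$, then $Ae^\lambda\mapsto Av$ is an isomorphism $M_\lambda\to M_\mu$. So $\mu=\lambda$ and $v\in\CC e^\lambda$. Now (P) follows from the semisimplicity of finite-dimensional $*$-algebras.

\subsection{Theorem I}
In this subsection we assume Theorem II, which is proved independently in section \ref{proofII}.

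Let $\pi$ be a cover of degree $k$ of a pointed curve $\X$, with smooth and possibly disconnected source. Mark the points over the $p_i$, and take roots of the $t_i$ as coordinates. A level one block $\Psi$ on the cover is a linear form on a tensor power of $\cF_k$, extended by zero on the other sectors and labels. Vectors $v_i\in M_{\lambda_i}$ give maps $\cH_{\lambda_i}\to\cF_k$, and hence a block $\Psi[\vec v]\in V_k(\X;\vec\lambda)$. Let $S(\X;\vec\lambda)$ be the span of all these blocks.

\begin{prop}\label{parabolic}
For every smooth stable pointed curve, $V_k(\X;\vec\lambda)$ is spanned by the blocks $\Psi[e^{\lambda_1},\dots,e^{\lambda_n}]$ attached to covers totally ramified over the marked points.
\end{prop}

This contains Theorem I. Indeed, if $\pi$ is totally ramified over $p$, then under uniformization $\pi^*$ is induced by the substitution $t=w^k$ on loops. So $r_\pi$ is dual to the inclusion $\cV_0\subset H[k]$, which means that $r_\pi\Psi=\Psi[e^0]$.

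Let $\mathcal B$ be the space of linear forms which agree, on each finite-dimensional subspace, with a linear combination of forms $\Psi$. For $\Psi\in\mathcal B$ we still have $\Psi[\vec v]\in S$.

\begin{lem}\label{stable}
The space $\mathcal B$ is stable under $\cT_k$ acting at any marked point. Consequently $S$ is spanned by the blocks of Proposition \ref{parabolic}.
\end{lem}

\begin{proof}
Sew a join cover to the given cover over $p_i$, with parameter $q$ on the base, using the covers $t=z^a$ for the remaining points over $p_i$. The result is another cover of $\X$, and it carries the block $\sum_\delta q^\delta\,\Psi\circ\sigma_\delta$. Varying $q$ shows that each coefficient lies in $\mathcal B$. Cuts are treated in the same way, and the other generators are clear. The last assertion follows from $M_\lambda=\cT_ke^\lambda$.
\end{proof}

\begin{lem}\label{flat}
The spaces $S(\X;\vec\lambda)$ form a subbundle preserved by $\nabla$.
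\end{lem}

\begin{proof}
A cover extends along any one-parameter deformation of $\X$, and $\Psi$ extends to a flat section. Choose the lift of $\partial$ in (b) tangent to the branch locus, so that it lifts to the cover. Let $T'$ be the Sugawara action of level one on the cover. The operators $T'(\chi_i)-T(\chi_i)$ commute with the loop algebra, so they act on the $M_{\lambda_i}$. Therefore $\nabla(\Psi[\vec v])$ is a combination of blocks $\Psi[\vec v\,']$. Thus all the derivatives of $\Psi[\vec v]$ lie in $S$. The span of the derivatives of a holomorphic section is parallel, so parallel transport maps $S$ into $S$.
\end{proof}

\begin{lem}\label{sew}
The isomorphism $s_q$ maps $\bigoplus_\mu S(\widetilde\X;\vec\lambda,\mu,\mu^*)$ onto $S(\X_q;\vec\lambda)$.
\end{lem}

\begin{proof}
By analytic continuation in the branch points, $S(\X_q;\vec\lambda)$ is spanned using covers with no branch point in the neck. Such a cover is sewn from a cover of $\widetilde\X$ with the same sector at the two sewn points, and its blocks are sums of sewn blocks $\Psi_q$. Decomposing that sector by \eqref{Fk} gives
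$$ s_q^{-1}\big(\Psi_q[\vec v]\big)=\sum_jq^jB_j(\Psi),\qquad B_j(\Psi)=\sum_{\mu,n}\Psi[\vec v,n,n^*]. $$
Here $n$ runs through a basis of the finite-dimensional part of $M_\mu$ in the given sector on which $E$ exceeds the conformal weight of $\mu$ by $j$, and $n^*$ runs through the dual basis. This proves one inclusion.

By Lemma \ref{flat} and (c), the subspace $s_q^{-1}S(\X_q;\vec\lambda)$ does not depend on $q$. So it contains each $B_j(\Psi)$, and this remains true for $\Psi\in\mathcal B$. Take the sector $H[k]$ and compose $\Psi$ with the operator given by (P). We find that the subspace contains $\Psi[\vec v,e^\mu,e^{\mu^*}]$. By Lemma \ref{stable}, this proves the other inclusion.
\end{proof}

Let $\Pi$ be the set of non-zero minuscule weights. For $\GG$, $\FF$ and $\EE_8$, which have none, let $\Pi$ consist of the dominant short root. We may assume $k\ge2$.

\begin{lem}\label{three}
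On the three-pointed sphere, $S(\lambda,\omega,\mu^*)=V_k(\lambda,\omega,\mu^*)$ for $\omega\in\Pi$. This space is non-zero if $\mu-\lambda\in W\omega$.
\end{lem}

\begin{proof}
Place the weights at $0,1,\infty$. A block is determined by the linear form $B(v)$ obtained by evaluating it on $v_\lambda\ot v\ot v_{-\mu}$, for $v$ of weight $\mu-\lambda$ in the finite-dimensional module $U_\omega$.

Let $\alpha=\mu-\lambda\ne0$. The space of blocks has dimension at most one, and it is zero unless $\alpha\in W\omega$. In that case use the cover $t=z^k$. If $G\neq\EE_8$, put $e^\omega$ at one point over $t=1$ and $e^0$ at the others. The block is non-zero by Lemma \ref{extremal}(iii). If $G=\EE_8$, use $\sum_jc_je^\theta_{(j)}$ with $\sum c_j=0$, where $e^\theta_{(j)}$ is placed at $z=\zeta^j$ and $\zeta=e^{2\pi i/k}$. Then $B$ is proportional to $\sum c_j\zeta^{j((\alpha,\lambda)+1)}$. The integers $(\alpha,\lambda)$ and $(\alpha,\mu)=(\alpha,\lambda)+2$ both lie in $[0,k]$ or both in $[-k,0]$. So $k$ does not divide $(\alpha,\lambda)+1$, and $B\ne0$ for suitable $c_j$.

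Let $\mu=\lambda$. Only $\GG$, $\FF$ and $\EE_8$ have to be considered. Let $\lambda_i$ be the affine Dynkin labels of $\lambda$, and let $k_i$ be the level of $\omega_i$, with $\omega_0=0$ and $k_0=1$. If $\lambda_i>0$, we use the disjoint union of the covers $z^{k_i}$ and $z^{k-k_i}$, with the vector $e^{\omega_i}\ot e^{\lambda-\omega_i}$ over $0$ and over $\infty$.

For $\GG$ and $\FF$, the lines $e_{\alpha_i}U_\omega[-\alpha_i]$ with $\alpha_i$ short and simple give a basis of $U_\omega[0]$. The form $B$ vanishes on the $i$-th line if $\lambda_i=0$. If $\lambda_i>0$, put $e^\omega$ on the first component of the cover. This gives a block of type $(\omega_i,\omega,\omega_i)$. It is non-zero, because a translation as in Lemma \ref{extremal} turns it into the invariant trilinear form evaluated on two opposite weights and on $U_\omega[0]$. So it is a multiple of the $i$-th dual basis vector, and these forms span.

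For $\EE_8$, the form $B$ on the Cartan subalgebra vanishes on $\alpha_i$ if $\lambda_i=0$, including $\alpha_0=-\theta$. So $B$ is parallel to the face of the alcove containing $\lambda/k$. Put $e^\theta_{(1)}-e^\theta_{(2)}$ on two points, one in each component. This gives $B=\omega_i/k_i-(\lambda-\omega_i)/(k-k_i)$, a non-zero multiple of $\omega_i/k_i-\lambda/k$. These vectors span the direction of the face.
\end{proof}

We can now prove Proposition \ref{parabolic}. Call $\nu\in P_k$ \emph{good} if $S(\lambda,\mu,\nu)=V_k(\lambda,\mu,\nu)$ for all $\lambda,\mu$. The weights in $\Pi$ are good.

Suppose that $\nu'$ is good and that $\nu-\nu'\in W\omega$ with $\omega\in\Pi$. Apply Lemmas \ref{flat} and \ref{sew} to the sphere with weights $\lambda,\mu,\nu',\omega$. The decomposition $(\lambda,\nu'\,|\,\mu,\omega)$ shows that $S=V_k$ on this sphere. The decomposition $(\lambda,\mu\,|\,\nu',\omega)$ then shows that $\nu$ is good, since $V_k(\nu',\omega,\nu^*)\ne0$.

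By inspection of the root systems, each $\omega_i$ is joined to $0$ by a chain of fundamental weights of level at most $k_i$, with steps in $W\Pi$. Hence all of $P_k$ is connected by such steps, and every weight is good. A decomposition into pairs of pants, together with Lemmas \ref{stable}, \ref{flat} and \ref{sew}, completes the proof. \qed

\subsection{Theorem II}\label{proofII}
We argue by induction on $k$, the case $k=1$ being trivial. Let $Y\subset\cF_k$ be the orthogonal complement of $\bigoplus\cH_\lambda\ot\cT_ke^\lambda$. It is graded and stable under $\gh$ and $\cT_k$. The main point is to show that $Y=0$. Suppose that $Y\neq0$.

By induction and (P), for $r\ge2$ we have
\begin{equation}\label{Y}
Y\cap(\cF_{a_1}\ot\cdots\ot\cF_{a_r})=\bigoplus_{\vec\beta}Y_{\vec\beta}\ot M_{\beta_1}\ot\cdots\ot M_{\beta_r},
\end{equation}
where $Y_{\vec\beta}=Y\cap(\cV_{\beta_1}\ot\cdots\ot\cV_{\beta_r})$. Repeated joins take $e^{\beta_1}\ot\cdots\ot e^{\beta_r}$ to $e^{\sum\beta_j}$. With Lemma \ref{prv}(ii), this gives:

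\medskip
\noindent$(*)$ \emph{$Y_{\vec\beta}$ does not contain the Cartan component. For $r=2$ it contains no highest weight vector of extremal type.}

\bigskip
\noindent\emph{The exceptional groups.}
Fix $\kappa>0$ and put $E_\kappa=E-\kappa\sum_j1/a_j$. Choose a homogeneous unit vector $v\in Y$ which minimizes $E_\kappa$ among the sectors with $r\ge2$. By \eqref{Y} we can take for $v$ a highest weight vector of some $Y_{\vec\beta}$.

Since $\sum_a a(n-a)=n(n^2-1)/6$, averaging in Proposition \ref{torus} shows that a homogeneous vector of $H[n]$, $n\geq2$, has a non-zero cut which raises $E_\kappa$ by at most $s_n/n$, where
$$ s_n=\frac c4-\kappa\Big(5-\frac6{n+1}\Big). $$
Consider two factors of $v$, of lengths $a\ge b$. Cutting the first one cannot lower $E_\kappa$. Hence
\begin{equation}\label{lower}
m'\ge\kappa\Big(\frac{(a-b)^2}{ab}+1\Big)\qquad\text{if }a>b .
\end{equation}
If $r\ge3$, joining the two factors cannot lower $E_\kappa$. If $r=2$, joining them and then cutting again cannot lower it. Hence
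\begin{equation}\label{upper}
m\le\kappa\Big(\frac{(a+b)^2}{ab}-1\Big)+s,\qquad s=\begin{cases}0&\text{if } r\ge3,\\ s_k&\text{if } r=2.\end{cases}
\end{equation}
For $r\geq3$ this means that $v$ involves only those components of the product of the two factors which satisfy \eqref{upper}. Altogether,
\begin{equation}\label{both}
m-m'\le2\kappa+s\quad\text{if }a>b,\qquad m\le3\kappa+s\quad\text{if }a=b.
\end{equation}

Except for $\FF$ with $k\le4$, we take $\kappa=d/3$, and we choose the minimizer with $r$ as small as possible. If $r\ge3$, the inequalities \eqref{both} are then strict. By Lemma \ref{pair}, the gaps of all the pairs of factors vanish on $v$. Their sum vanishes only on the Cartan component, which contradicts $(*)$. So $r=2$.

\medskip
\emph{The group $\GG$, and $\FF$ with $k\ge5$.} If $a>b$, then \eqref{both} gives $m-m'\le\frac25$ for $\GG$ and $m-m'\le\frac{23}{30}$ for $\FF$. Both are less than $d$, so $\Gamma=0$. If $a=b$, it gives $m\le\frac7{10}$ for $\GG$, and $m<1$ for $\FF$ since then $k\geq6$. So $\Gamma\le\Gamma_0$ by Lemma \ref{equal}. In each case $v$ is of extremal type, which contradicts $(*)$.

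\medskip
\emph{Type $\EE$.} Here $m-X_0$ is an integer and $c$ is the rank. By \eqref{both} we have $m-m'<2$, except possibly when $G=\EE_8$, $k=2$ and $m=2$. For $k=2$ and $\EE_8$ we may take $v$ symmetric or skew. In the exceptional case Lemma \ref{positive}(ii) gives $\Gamma\le16$, whereas $(*)$ and \eqref{nonext} give $\Gamma\ge N\ge31$.

So $\deg R\le1$ and $m\le X_0+1$. By \eqref{poly},
$$\Gamma=m-X_0-1+R(0)\le R(0).$$
By \eqref{upper},
$$ \frac{2abm}{k^2}\le\frac23+\frac{2ab}{k^2}\Big(\frac c4-2+\frac2{k+1}\Big). $$
Thus $2abm/k^2$ is at most $\frac34,\frac78,\frac89$ for $\EE_6,\EE_7,\EE_8$; for $\EE_8$ and $k=2$ we use $m\le1$ instead. Lemma \ref{positive}(i) gives $\Gamma\le4,8,9$ respectively, so $\Gamma\le c+1$.

If all the affine simple roots occurred in $\eta$, then \eqref{gap} would give $\Gamma\ge c+2$. So Lemma \ref{root} applies, and $\langle e^\nu,\sigma v\rangle\neq0$. This contradicts $v\in Y$.

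\medskip
\emph{The group $\FF$ with $k\le4$.} Take $\kappa=c/12$, and choose the minimizer with $r$ as large as possible. Now $s_n\le0$ for all $n\geq2$, so all the $a_j$ equal $1$. By \eqref{both}, every pair has $m\le c/4$.

Let $x$ be the label of the last factor, and let $n\le3$ be the number of other factors with this label. Let $\Gamma_{jk}$ be the gap of the factors $j$ and $k$. Lemma \ref{equal} gives
$$\Big\langle v,\sum_{j<k}\Gamma_{jk}\,v\Big\rangle\le n|\alpha_x|^2.$$
On the other hand, let $\Lambda_x$ be the highest weight of the last factor and $\Sigma$ the sum of the others. Apply \eqref{Y} to $\cF_{k-1}\ot\cF_1$. By $(*)$ and \eqref{nonext}, on every component which occurs in $v$ we have
$$ \sum_{j<k}\Gamma_{jk}=(\Sigma,\Lambda_x)-\Omega\ge(\Sigma,\Lambda_x-\mu)+N\ge\tfrac n2|\alpha_x|^2+N . $$
Hence $N\le\frac32|\alpha_x|^2$ on some component. But $N\ge4$ and $|\alpha_x|^2=2$ if $x=0$, while $N\ge6$ and $|\alpha_x|^2=1$ if $x=\tau$. This is a contradiction.

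\bigskip
\noindent\emph{The classical groups.}
By Lemma \ref{prv}(i), $Y\cap H^{\ot k}\ne0$. We call the $k$ factors sheets. Let $\Phi(t)$ be the $G$-invariant contraction of two level one primary fields of dual types, acting on two different sheets.

The modes of $\Phi$ preserve $Y$. Indeed, the blocks on the covers $t=z(z-u)/(z-1)$ define operators on the two sheets. For small $u$ these are series of products of a cut and a join, so their matrix elements between $Y$ and $Y^\perp$ vanish. By analytic continuation they vanish for all $u$. The operators $\Phi(1)$ are their leading terms at $u=1$.

We now use free fermions \cite{F,H}. Let $U$ be the defining representation. On each sheet take fermions with values in $U\oplus U^*$ for $\SL$, in $U\ot\CC^2$ for $\Sp$, and in $U$, with either periodicity, for $\Spin$. The total Fock space has the form $\bigoplus H_{x_1}\ot\cdots\ot H_{x_k}\ot Z_{\vec x}$, where $\gh$ acts trivially on $Z_{\vec x}\neq0$. Let $\widetilde Y$ be the subspace defined by $Y$.

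The $G$-invariant bilinears are the currents of $\g'=\mathfrak{gl}_k$, $\mathfrak{sp}_{2k}$ or $\mathfrak{so}_k$. Each of them acts on the $Z_{\vec x}$ alone, or is a sum of products of a field $\Phi$ with a field on the $Z_{\vec x}$. So they preserve $\widetilde Y$. For $\SL$ we replace $\g$ by $\mathfrak{gl}(U)$, which only adds a non-negative term to the gap. The embedding of $\g\oplus\g'$ is conformal. So for every set $I$ of sheets, $(|I|+h)L_0^I$ is, up to a constant, half the sum of the normally ordered Casimir operators of $\g_I$ and $\g'_I$.

Let $J$ consist of one sheet for $\SL$ and $\Sp$, and of two sheets of equal periodicity for $\Spin$ with $k\ge3$. Let $I$ be its complement. Let $Q$ be the standard Cartan element of $\g'_J=\mathfrak{gl}_1$, $\mathfrak{sl}_2$ or $\mathfrak{so}_2$. The currents linking $I$ to $J$ have $Q$-charge $\pm1$. Subtracting the identities for $I$ and $J$ from the one for $I\cup J$, we find that the gap between $I$ and $J$ is
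$$ \Gamma=\sum A^*A+B. $$
Here $A$ runs through the suitably normalized modes of the linking currents which lower $L_0$, or preserve $L_0$ and raise $Q$. The operator $B$ commutes with the loop algebras of $\g_I$ and $\g_J$.

Evaluating on Cartan components shows that $B\le0$. Choose $v\in\widetilde Y$ with $L_0$ minimal, and then with $Q$ maximal. All the $A$ kill $v$, so $\langle v,\Gamma v\rangle\le0$. Hence $v$ lies in Cartan components, which contradicts \eqref{Y} and $(*)$.

There remains $\Spin_n$ with $k=2$. If the two periodicities differ, the current of $\mathfrak{so}_2$ has no zero mode, and the same argument applies with $|I|=|J|=1$. Otherwise the two sheets carry $n$ complex fermions. Their spectral flow fields, of $\mathfrak{so}_2$-charge $\pm n/2$, are built from the fields $\Phi$ of spinor type, so they preserve $\widetilde Y$. Thus $\widetilde Y$ contains a highest weight vector for $\widehat{\mathfrak{so}}_n$ in the Neveu--Schwarz sector which is a Heisenberg vacuum of charge $j$, with $|j|\le n/2$.

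By the branching rule for $\widehat{\mathfrak{so}}_n\subset\widehat{\mathfrak{sl}}_n$ \cite{KW1}, such a vector lies in the lowest degree part $\Lambda^{|j|}U$, or else $j=0$ and it is $e^{\omega_1}\ot e^{\omega_1}$. In the first case it contains a term $e^0\ot e^\nu$. After projecting on labels, we contradict $(*)$ in both cases.

\bigskip
\noindent\emph{Irreducibility and inequivalence.}
We have shown that $M_\lambda=\cT_ke^\lambda$. A non-zero graded submodule is therefore not orthogonal to $e^\lambda$. Projecting on the sector $H[k]$ and on the lowest degree, we see that it contains $e^\lambda$. So $M_\lambda$ is irreducible.

A homogeneous isomorphism $M_\lambda\to M_\mu$ maps $\CC e^\lambda$ to $\CC e^\mu$. By (P) at level $k-1$, it respects the intersections with $\cV_\beta\ot H_x\subset H[k-1]\ot H[1]$, for all $\beta\in P_{k-1}$ and all $x$. By Lemma \ref{extremal}, the least energy in $M_\lambda\cap(\cV_\beta\ot H)$ is $\ell(\beta)/(k-1)+\ell(\lambda-\beta)$, and it occurs only for the label of $\lambda-\beta$. So $\lambda-\beta$ and $\mu-\beta$ have the same label, and
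$$ \ell(\lambda-\beta)-\ell(\lambda)/k=\ell(\mu-\beta)-\ell(\mu)/k . $$
Taking $\beta=0$ gives $|\lambda|=|\mu|$. It then follows that $(\lambda-\mu,\beta)=0$ for all $\beta\in P_{k-1}$.

If $\lambda$ or $\mu$ lies in the linear span of $P_{k-1}$, these two facts give $\lambda=\mu$. Otherwise both are fundamental weights of level $k$. By inspection, two distinct fundamental weights with the same level and the same label have different lengths. So $\lambda=\mu$ in all cases. \qed

\subsection{Corollary}
A $G$-bundle $E$ is semistable if and only if some section of some positive power of $\cL$ does not vanish at $E$. Indeed, a power of $\cL$ descends to an ample bundle on the moduli space and its sections extend to the stack \cite{KNR}, while all sections vanish at an unstable bundle by the Hilbert--Mumford criterion. By Theorem I the section can be taken of the form $r_\pi\Psi$, whose value at $E$ is $\Psi(\pi^*E)$. \qed

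\section{Some remarks}

\subsection{The group $\SL_r$}
The space $V_1(C')$ is spanned by the theta divisors of the line bundles $L$ of degree $g(C')-1$ \cite{BNR}. The map $r_\pi$ sends such a divisor to the theta divisor of the rank $k$ bundle $\pi_*L$. So Theorem I gives the surjectivity of the strange duality map, which was not used in the proof.

\subsection{The group $\GG$}
By \cite[Theorem I]{GP}, the level one space of any cover is canonically a space of pairs of $\SL_2$-theta functions of levels $3$ and $1$. By Theorem I, the $\GG$-theta functions of every level are obtained from these spaces.

\subsection{Open questions}
We have not determined the relations among the spanning sections, and we give no explicit bound for the number of branch points needed. It would be interesting to know whether, for the exceptional groups and a general curve, the finitely many unramified covers of degree $k$ are enough.

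\end{document}
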